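\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{crit}[theorem]{Direct Limit Criterion}

\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\SL{\mathbf{SL}}
\def\V{\mathcal{V}}
\def\F{\mathcal{S}}
\def\K{\mathcal{K}}
\def\C{\mathcal{C}}
\def\A{\mathcal{A}}
\def\G{\mathcal{G}}
\def\one{\mathbf{1}}
\def\ep{\varepsilon}

\begin{document}

\title{$\SL_n(\Z[t])$ is $F_{n-2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\SL_n(\O[t])$ is of type $F_{n-2}$ for the ring of
integers $\O$ of any number field. This is optimal for every $n$.
\end{abstract}

\section{Introduction}

Most of what is known about the higher finiteness properties of
$\SL_n(\Z[t])$ is negative.

By Nagao's theorem of 1959, $\SL_2(\Z[t])$ is not finitely generated
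\cite{Na}, and Krsti\'c--McCool showed in 1999 that $\SL_3(\Z[t])$ has
no finite presentation \cite{KM}. Bux--Mohammadi--Wortman proved for
all $n$ that $\SL_n(\Z[t])$ is not of type $FP_{n-1}$ \cite{BMW}.
Gandini extended this to simple groups over $\O[t]$, where $\O$ is the
ring of integers of a number field \cite{Ga}.

In the positive direction, Suslin proved finite generation for
$n\geq3$ \cite{Su1}. Finite presentability for $n\geq5$ follows from
that of Steinberg groups \cite{RS,KM} together with stability for
$K_2$. We know of no earlier result that gives finite presentability
for $n=4$, or type $FP_3$ for any $n$.

Over a finite field the answer is complete: Bux--K\"ohl--Witzel proved
that $\SL_n(\mathbb F_q[t])$ is of type $F_{n-2}$ \cite{BGW,BKW}.

Here we prove that the bound of \cite{BMW} is sharp.

\begin{theorem}\label{t:main}
If $\O$ is the ring of integers of a number field and $n\geq2$, then
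$\SL_n(\O[t])$ is of type $F_{n-2}$.
\end{theorem}

A group is \emph{of type $F_m$} if it has a classifying space with
finite $m$-skeleton. For $m\geq2$ this is equivalent to being finitely
presented and of type $FP_m$.

With \cite{BMW} and \cite[Corollary 4.1]{Ga},
Theorem~\ref{t:main} gives
\[
\SL_n(\O[t])\text{ is }F_m\iff \SL_n(\O[t])\text{ is }FP_m\iff m\leq n-2.
\]
In particular, $\SL_4(\Z[t])$ is finitely presented.

\subsection{Outline of paper}

Put $R=\O[t]$ and $\Gamma=\SL_n(R)$. We compare two $\Gamma$-complexes.
One is cocompact up to homology in low degrees, and the other has
finitely generated homology in low degrees.

Section~\ref{s:hemi} proves an integral analogue of Schulz's theorem on
hemisphere complexes \cite{Sch}. As in his proof, we remove vertices
whose links bound in what remains. Over $\O$ the bounding chains have
to be built from very special pieces.

In Section~\ref{s:stab} we assemble the first complex, $X$, from
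nilpotent groups modelled on the stabilizers in \cite{So}. We study it
with the zonotope height function of \cite{BGW}.

Section~\ref{s:bases} shows that the complex of partial bases of $R^n$
is acyclic one degree beyond the range that the stable range condition
provides \cite{vdK2,Su3}. The induction is adapted from the one that
Church--Farb--Putman use for Dedekind domains \cite{CFP}. The extra
degree comes from cutting down to a suitable curve, an idea of
Vaserstein (see \cite{SV}).

The second complex is Volodin's complex $\V_n$. In
Section~\ref{s:vol} we improve Suslin's stability range for it by one,
using his method of covering it by column stabilizers \cite{Su3}.

In Section~\ref{s:body} we map $\V_n$ to $X$ and deduce
Theorem~\ref{t:main}.

Homology is integral. A complex is \emph{$d$-acyclic} if its reduced
homology vanishes in degrees at most $d$. So $(-1)$-acyclic means
nonempty, and there is no condition for $d<-1$.

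\section{Hemispheres}\label{s:hemi}

Let $I$ be a finite nonempty set with a total preorder $\preceq$. We
call its equivalence classes \emph{classes}, and we write $r(I)$ for
their number. Subsets of $I$ carry the induced preorder. Let $U(I)$ be
the group of $I\times I$ matrices $u$ over $\O$ with $u_{ii}=1$, and
with $u_{ij}=0$ for $i\neq j$ unless $i\prec j$.

A \emph{summand of type} $S\subseteq I$ is a submodule $u\O^S$ of
$\O^I$ with $u\in U(I)$. Equivalently, it has a basis $(b_i)_{i\in S}$
with $b_i\in e_i+\langle e_k: k\prec i\rangle$. We say that $b_i$ has
\emph{leading term} $e_i$. If $V\subseteq V'$ are summands of types $S$
and $S'$, then $S\subseteq S'$, and such a basis of $V$ extends to one
of $V'$. Hence $U(I)$ is transitive on the flags of summands of a given
type, and the summands between $V$ and $V'$ correspond to those of
$V'/V\cong\O^{S'\setminus S}$.

A \emph{family} on $I$ is a set $\F$ of nonempty proper subsets of $I$.
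Let $K(\F)$ be the chain complex that is free in degree $p$ on the
flags of summands
\[
0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_p=\O^I
\]
in which $V_1,\dots,V_{p-1}$ have types in $\F$. The differential is
$\sum_{k=1}^{p-1}(-1)^k(\text{omit }V_k)$. This is the reduced chain
complex of a poset, shifted up by two. We write $H_d(\F)$ for its
homology. For $\xi\in\mathbb R^I$ we put $\xi(S)=\sum_{i\in S}\xi_i$.

The goal of this section is

\begin{proposition}\label{p:hemi}
(i) If $\eta\in\mathbb R^I$ and $c\geq\max\{0,\eta(I)\}$, then the
family $\{S:\eta(S)\leq c\}$ has homology only in degree $|I|$.

(ii) Suppose $\xi\in\mathbb R^I$ is nonzero, $\xi(I)=0$, and
$\xi_i\geq\xi_j$ whenever $i\preceq j$. Then the family
$\{S:\xi(S)<0\}$ has no homology in degrees $d<r(I)$.
\end{proposition}

\subsection{Removing a type}

Let $S\in\F$ and $\F^-=\F\setminus\{S\}$. Define families on $S$ and on
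$I\setminus S$ by
\[
\F_S=\{A\in\F:A\subsetneq S\},\qquad
\F^S=\{A':\emptyset\neq A'\subseteq I\setminus S,\ S\cup A'\in\F\}.
\]
Then
\begin{equation}\label{e:quot}
K(\F)/K(\F^-)\cong\bigoplus_{V\text{ of type }S}K(\F_S)\otimes K(\F^S).
\end{equation}
For each $V$, translate by $U(I)$ so that $V=\O^S$, and let
$W=\O^{I\setminus S}$. The \emph{shuffle map} sends a flag $(V_a)$ of
$V$ and a flag $(W_b)$ of $W$ to the usual signed sum, over monotone
lattice paths, of the flags $(V_a\oplus W_b)$. It is a chain map, and
exactly one of these flags passes through $V$.

\begin{lemma}\label{l:split}
Suppose $A\cup A'\in\F$ for all $A\in\F_S\cup\{\emptyset\}$ and
$A'\in\F^S\cup\{I\setminus S\}$. Then $H_*(\F^-)\to H_*(\F)$ is
injective.
\end{lemma}

\begin{proof}
The shuffle maps take values in $K(\F)$, and they form a section of the
projection onto \eqref{e:quot}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hemi}(i)]
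First consider the family of all types, with $|I|\geq2$. We use
Quillen's proof of the Solomon--Tits theorem. Let $i$ be minimal in $I$
and let $\ell=\O e_i$. If $V$ is a summand, then so is $V+\ell$. The
nonzero summands with $V+\ell\neq\O^I$ form a contractible poset,
because $V\subseteq V+\ell\supseteq\ell$. The remaining proper summands
have type $I\setminus\{i\}$, and the link of each is the full poset for
$I\setminus\{i\}$. By induction on $|I|$, the homology is concentrated
in degree $|I|$.

Now remove the types with $\eta(S)>c$ one at a time, in order of
decreasing $\eta(S)$, and in order of decreasing size in case of ties.
When $S$ is removed, the sets in Lemma~\ref{l:split} satisfy
$\eta(A)\leq\eta(S)$ and $\eta(A')<0$. So $\eta(A\cup A')<\eta(S)$, and
$A\cup A'$ is still present. The lemma applies at every step.
\end{proof}

For $\xi$ with $\xi(I)=0$ and for $\emptyset\neq B\subseteq I$, put
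\begin{align*}
\K_B&=\{S:\xi(S)<0\}\cup\{S:\xi(S)=0,\ B\subseteq S\},\\
\C_B&=\K_B\cup\{S:\xi(S)=0,\ B\cap S=\emptyset\}.
\end{align*}

\begin{lemma}\label{l:KC}
The map $H_*(\K_B)\to H_*(\C_B)$ is injective. If $|B|=1$, then $\K_B$
has homology only in degree $|I|$.
\end{lemma}

\begin{proof}
Remove the types in $\C_B\setminus\K_B$ in order of decreasing size. In
Lemma~\ref{l:split} we have $\xi(A)\leq0$ and $\xi(A')\leq0$. If both
vanish, then $B\subseteq S\cup A'$, and so $B\subseteq A'$. Thus
$A\cup A'\in\K_B$ in all cases. If $|B|=1$, then
$\C_B=\{S:\xi(S)\leq0\}$, and Proposition~\ref{p:hemi}(i) applies.
\end{proof}

\subsection{Twisted shuffles}

\begin{proof}[Proof of Proposition~\ref{p:hemi}(ii)]
Number $I$ as $1,\dots,N$ compatibly with $\preceq$. Let $q$ be the
first index at which $\xi$ is minimal, so that $\xi_q<0$. Then
$\K_{[1,q]}=\{S:\xi(S)<0\}$. We prove by induction on $N$ that
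\begin{equation}\label{e:claim}
H_d(\K_{[s,q]})=0\qquad\text{for }1\leq s\leq q\text{ and }d<r(I).
\end{equation}
The case $s=q$ is Lemma~\ref{l:KC}. For $s\leq i<q$ we will show, by
downward induction on $i$, that
\begin{equation}\label{e:inj}
H_d(\K_{[s,q]})\to H_d(\K_{[s,q]\setminus\{i\}})
\text{ is injective for }d<r(I).
\end{equation}
Taking $i=s$ then gives \eqref{e:claim}, by downward induction on $s$.

Let $B=[s,q]\setminus\{i\}$. To pass from $\K_B$ to $\K_{[s,q]}$,
remove the types $S$ with $\xi(S)=0$, $B\subseteq S$ and $i\notin S$,
in order of decreasing size. Let $\F$ be the family just before $S$ is
removed. Then $\F_S$ is the family $\K_B$ on $S$, and $\F^S$ is the
family $\K_{\{i\}}$ on $I\setminus S$. We must show that
$H_d(\F^-)\to H_d(\F)$ is injective for $d<r(I)$.

\medskip\noindent\emph{Case 1: $S$ is not a union of classes.}
In $S$, the set $B$ is an interval that ends at the first index where
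$\xi$ is minimal. So \eqref{e:claim} applies to $\F_S$, and
Lemma~\ref{l:KC} applies to $\F^S$. Thus \eqref{e:quot} has no homology
in degrees below $r(S)+r(I\setminus S)$. This number is at least
$r(I)+1$, which gives injectivity.

\medskip\noindent\emph{Case 2: $S$ is a union of classes.}
Now $i\notin S$ and $i+1\in S$ lie in consecutive classes. With
$V=\O^S$ and $W=\O^{I\setminus S}$, let $\psi$ be the automorphism that
sends $e_i$ to $e_i+e_{i+1}$ and fixes the other $e_k$. It is the
identity on $V$ and on $\O^I/V$.

Let $V'\subseteq V$ and $W'\subseteq W$ be summands of types $A$ and
$A'$. We claim that $V'\oplus\psi W'$ is a summand, of type
\[
\begin{cases}
((A\cup A')\setminus\{i\})\cup\{i+1\}&\text{if }i\in A'\text{ and }i+1\notin A,\\
A\cup A'&\text{otherwise.}
\end{cases}
\]
Indeed, $\psi$ preserves the leading term of each basis vector $b_k$ of
$W'$ with $k\neq i$, because the class of $i+1$ lies in $S$. If
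$i\in A'$, then $\psi b_i$ has leading term $e_{i+1}$. If also
$i+1\in A$, then $\psi b_i-b_{i+1}$ has leading term $e_i$, because the
class of $i$ misses $S$. This proves the claim.

Follow the shuffle map by $\psi$, and consider a term
$V'\oplus\psi W'$ of a resulting flag, other than $0$ and $\O^I$. Since
$\xi_i\geq\xi_{i+1}$, its type has negative weight unless
$\xi(A)=\xi(A')=0$. In that case there are three possibilities.
\begin{itemize}
\item[(a)] $B\subseteq A$ and $i\in A'$. The type lies in $\K_{[s,q]}$.
\item[(b)] $B\subseteq A$ and $A'=\emptyset$. The type lies in $\F$.
\item[(c)] $A=\emptyset$ and $i\in A'$. The type is
$(A'\setminus\{i\})\cup\{i+1\}$.
\end{itemize}
If $i+1=q$, then $\xi_i>\xi_{i+1}$, so the type in (c) has negative
weight. The twisted shuffle maps then give a section as in
Lemma~\ref{l:split}, and we are done.

If $i+1<q$, let $B'=[s,q]\setminus\{i+1\}$. The type in (c) misses
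$B'$, so it lies in $\C_{B'}$. No lattice path meets both (b) and (c).
Hence the twisted shuffle maps take values in $K(\F)+K(\C_{B'})$. As
$S\notin\C_{B'}$, they give a section of the projection of this complex
onto \eqref{e:quot}. Therefore
\[
H_d\big(K(\F^-)+K(\C_{B'})\big)\to H_d\big(K(\F)+K(\C_{B'})\big)
\]
is injective. Next, $\F^-\cap\C_{B'}=\K_{[s,q]}$, and
$H_d(\K_{[s,q]})\to H_d(\C_{B'})$ is injective by \eqref{e:inj} for
$i+1$ and Lemma~\ref{l:KC}. By Mayer--Vietoris, $H_d(\F^-)$ injects
into $H_d(K(\F^-)+K(\C_{B'}))$. The composite of these two injections
factors through $H_d(\F)$, which finishes the proof.
\end{proof}

\section{Stabilizers}\label{s:stab}

Let $\A=\{x\in\mathbb R^n:\sum x_i=0\}$, triangulated by the
hyperplanes $x_i-x_j\in\Z$. For $S\subseteq I=\{1,\dots,n\}$, let
$\one_S$ be the orthogonal projection to $\A$ of the indicator vector
of $S$. A simplex containing a vertex $x$ has vertices
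$x+\one_{S_0},\dots,x+\one_{S_{p-1}}$, where
\[
\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_p=I.
\]
We call the sets $I_k=S_k\setminus S_{k-1}$ its \emph{pieces}. Changing
$x$ permutes the pieces cyclically.

Let $\Pi$ be the $(n-1)$-dimensional permutohedron. Its faces
correspond to the total preorders $P$ on $I$. The face $P$ has
dimension $n-r(P)$, and passing to a subface enlarges the group $U(P)$.
For a vertex $x\in\A$, put
\[
G(P,x)=\{g\in \mathbf{Mat}_n(R): g(0)\in U(P),\ \deg g_{ij}\leq x_i-x_j\}.
\]
For a simplex $\tau$, let $G(P,\tau)$ be the intersection of these
groups over the vertices of $\tau$.

Define a total preorder $\preceq_x$ by declaring $i\prec_x j$ if
$x_i>x_j$, or if $x_i=x_j$ and $i\prec_Pj$. It has at least $r(P)$
classes. The elements of $G(P,x)$ are unitriangular for $\preceq_x$ and
have bounded degree. So $G(P,x)$ is a finitely generated nilpotent
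subgroup of $\Gamma$.

Taking the coefficient of $t^{x_i-x_j}$ in $g_{ij}$ defines a
surjective homomorphism $G(P,x)\to U(I,\preceq_x)$. The subgroup
$G(P,x)\cap G(P,x+\one_S)$ is the preimage of the stabilizer of $\O^S$.
So for $\tau\ni x$,
\begin{equation}\label{e:flags}
G(P,x)/G(P,\tau)=\{\text{flags of summands of types }S_1,\dots,S_{p-1}\}.
\end{equation}

Let $X$ be the quotient of $\Gamma\times\Pi\times\A$ in which $(g,y,x)$
is identified with $(gu,y,x)$ whenever $(y,x)$ lies in the open cell
$P\times\tau$ and $u\in G(P,\tau)$. This is a $\Gamma$-CW complex with
quotient $\Pi\times\A$. Its cell stabilizers are conjugates of the
groups $G(P,\tau)$.

\begin{proposition}\label{p:X}
There is a $\Gamma$-invariant subcomplex $X_0\subseteq X$, with
finitely many orbits of cells, such that $H_i(X,X_0)=0$ for
$i\leq n-2$.
\end{proposition}

\subsection{The height function}

Let $D$ be the projection of $\{-1,0,1\}^n$ to $\A$, and let
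\[
Z=\Big\{\sum_{d\in D}c_dd:|c_d|\leq1\Big\}.
\]
The \emph{height} $h(x)$ is the distance from $x$ to $Z$. The function
$h^2/2$ is proper, convex and differentiable. Its gradient is
$\xi(x)=x-\mathrm{pr}_Z(x)$. Since $Z$ is invariant under permutations
of the coordinates, so is $h$, and convexity gives
\begin{equation}\label{e:mono}
x_i\geq x_j\ \Longrightarrow\ \xi(x)_i\geq\xi(x)_j.
\end{equation}

The next lemma is the key property of zonotopes from
\cite[Section 2]{BGW}. We include a proof.

\begin{lemma}\label{l:zono}
If all differences of the points $p_1,\dots,p_m\in\A$ lie in $D$, then
the minimum of $h$ on their convex hull is attained at some $p_k$.
\end{lemma}

\begin{proof}
We may assume that the points are distinct. Let $y=\sum\lambda_lp_l$ be
in the convex hull, and write $z=\mathrm{pr}_Z(y)=\sum c_dd$ with
$|c_d|\leq1$ and $\sum c_d^2$ minimal. Draw an arrow $k\to l$ if
$k\neq l$ and $c_{p_k-p_l}>0$. There is no directed cycle, since
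lowering the coefficients along one would preserve $z$ and reduce
$\sum c_d^2$. So some $k$ has no outgoing arrow. Then
$z+p_k-y=z+\sum_l\lambda_l(p_k-p_l)$ lies in $Z$, and
$h(p_k)\leq h(y)$.
\end{proof}

Let $x$ be a vertex with $h(x)>0$, and let $\xi=\xi(x)$. Convexity and
Lemma~\ref{l:zono} give
\begin{equation}\label{e:down}
h(x+\one_S)<h(x)\iff\xi(S)<0.
\end{equation}
If $x'=x+\one_S$ has the same height as $x$, then $\xi(S)=0$ by
\eqref{e:down} and convexity. It follows that
$\langle\xi,\xi(x')\rangle\geq\langle\xi,x'-\mathrm{pr}_Z(x)\rangle=|\xi|^2$,
and so $\xi(x')=\xi$.

\subsection{Proof of Proposition~\ref{p:X}}

Let $X_0$ be the part of $X$ that lies over the finitely many simplices
of $\A$ whose vertices have height $0$. Let $X^P$ be the fibre of $X$
over an interior point of the face $P$, and let $X^P_0=X^P\cap X_0$.
Filtering by the skeleta of $\Pi$, we see that it suffices to prove
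\[
H_i(X^P,X^P_0)=0\qquad\text{for }i<r(P)-1.
\]

Filter $X^P$ by the greatest height of a vertex of a cell. Fix a height
$a>0$, and let $\tau$ be a simplex of $\A$ whose highest vertices have
height $a$. These vertices span the \emph{roof} of $\tau$. They all have
the same gradient $\xi\neq0$, and $\xi(I_k)=0$ for each piece $I_k$ of
the roof. Call a piece \emph{null} if $\xi$ vanishes identically on it.
Some piece of the roof is not null. The \emph{core} of $\tau$ is
obtained from the roof by deleting every vertex that lies between two
cyclically consecutive null pieces.

Filter the relative chain complex at height $a$ further, by the number
of non-null pieces of the roof plus the total size of its null pieces.
Deleting a vertex of $\tau$ that is not in the core changes neither the
core nor this number. Deleting a vertex of the core lowers either the
height or this number. Thus the associated graded complex is a direct
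sum, indexed by the cells of $X^P$ that lie over cores.

Let $\sigma$ be a core, with a vertex $x$ and pieces $I_1,\dots,I_p$.
Give the pieces the preorder $\preceq_x$. A simplex has core $\sigma$
exactly when it is obtained from $\sigma$ by inserting vertices of
height $a$ into null pieces and lower vertices into non-null pieces. By
\eqref{e:flags} and \eqref{e:down}, each summand over $\sigma$ is
therefore
\[
K(\F_1)\otimes\dots\otimes K(\F_p),
\]
shifted down by one, where $\F_k$ is the following family on $I_k$.

If $I_k$ is not null, then $\F_k=\{A:\xi(A)<0\}$. By \eqref{e:mono},
Proposition~\ref{p:hemi}(ii) applies to it.

If $I_k$ is null, put $y=x+\one_{S_{k-1}}$. Every $y+\one_A$ with
$A\subseteq I_k$ has height at least $a$, so
$\F_k=\{A:h(y+\one_A)\leq a\}$. By Lemma~\ref{l:zono}, the convex hull
of those $y+\one_A$ that have height greater than $a$ is disjoint from
the convex set $\{h\leq a\}$. Separate these two sets by a hyperplane.
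Since $y$ and $y+\one_{I_k}$ have height $a$, we obtain
$\F_k=\{A:\eta(A)\leq c\}$ with $c\geq\max\{0,\eta(I_k)\}$. So
Proposition~\ref{p:hemi}(i) applies.

In both cases $K(\F_k)$ has no homology below degree $r(I_k)$. Since
$\sum_kr(I_k)\geq r(P)$, the proposition follows from the K\"unneth
formula.\qed

\section{Partial bases}\label{s:bases}

We use two standard facts about the two-dimensional ring $R$. Finitely
generated projective $R$-modules are extended from $\O$ \cite{Qu3}, so
stably free modules are free. And if $(a_1,\dots,a_l,c)$ is a
unimodular row with $l\geq3$, then some row
$(a_1+b_1c,\dots,a_l+b_lc)$ is unimodular \cite{Ba}.

Let $M$ be free of rank $n$. We regard an ordered basis as a set of
pairs $(j,v_j)$, and we call $j\in\{1,\dots,n\}$ the \emph{colour} of
$v_j$. Let $\mathfrak b$ be an ideal, possibly $0$ or $R$, and let
$\lambda:M\to R/\mathfrak b$ be a surjective linear map. An ordered
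basis is \emph{admissible} if $\lambda(v_j)\in\{0,1\}$ for all $j$. Let
$B(M,\lambda)$ be the simplicial complex of nonempty proper subsets of
admissible bases. When $\mathfrak b=R$, every basis is admissible, and
we write $B(M)$.

An \emph{inflation} of a simplicial complex is obtained by replacing
each vertex with a nonempty set of copies. Its simplices are the sets
of copies that map bijectively onto simplices.

\begin{proposition}\label{p:bases}
If there is an admissible basis, then every inflation of
$B(M,\lambda)$ is $(n-3)$-acyclic.
\end{proposition}

\subsection{Cutting down to a curve}

We write $\mathbf E_n$ for the subgroup generated by elementary
matrices. We need the following theorem of Vaserstein \cite{Va}, whose
proof was corrected by Liehl \cite{Li}. Let $\O_S$ be a ring of
$S$-integers in a number field, where $S$ contains a finite place, and
let $\mathfrak c\neq0$ be an ideal. Then the group generated by the
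elementary $2\times2$ matrices with off-diagonal entry in $\mathfrak c$
contains the principal congruence subgroup of level $\mathfrak c^2$ in
$\SL_2(\O_S)$.

\begin{lemma}\label{l:curve}
Let $\mathfrak a\neq0$ be an ideal of $R$, and let $f_0\in R$ be a unit
modulo $\mathfrak a$. There is some $f\in f_0+\mathfrak a$ such that
$\SL_2(R/J)=\mathbf E_2(R/J)$ for every ideal $J$ containing $f$.
\end{lemma}

\begin{proof}
Let $k$ be the fraction field of $\O$. We may assume that $f_0\neq0$.
Choose $0\neq b\in\mathfrak a$ with $(f_0,b)=R$. Choose a monic $q\in R$
that is coprime to $f_0$ in $k[t]$ and has $\deg q>\deg f_0$. Let $c$
be a positive integer in the ideal generated by the coefficients of
$f_0$. The polynomial $f_0+(1+cz)bq$ is irreducible in $k[z,t]$. By
Hilbert's irreducibility theorem there is a rational integer
$s\equiv1\bmod c$, with $|s|>1$, such that $f=f_0+sbq$ is irreducible
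in $k[t]$.

Suppose that $f$ vanishes modulo a prime $\mathfrak p$ of $\O$.
Comparing degrees, we see that $f_0$ and $sb$ vanish modulo
$\mathfrak p$. Then $c\in\mathfrak p$, so $b$ vanishes too, which
contradicts $(f_0,b)=R$. Thus $f$ is primitive, and $A=R/(f)$ is a
subring $\O[\alpha]$ of a number field.

The leading coefficient of $f$ is not a unit, so $\alpha$ is not
integral. The normalization of $A$ is therefore a ring $\O_S$ in which
$S$ contains a finite place. It is finite over $A$, so the conductor
$\mathfrak c$ is nonzero. By Vaserstein's theorem, $\mathbf E_2(A)$
contains the kernel of $\SL_2(A)\to\SL_2(A/\mathfrak c^2)$. Every
proper quotient of $A$ is finite, and $\SL_2=\mathbf E_2$ over finite
rings. So $\SL_2=\mathbf E_2$ over $A$ and over all of its quotients.
\end{proof}

\subsection{Proof of Proposition~\ref{p:bases}}

We induct on $n$. The cases $n\leq2$ are clear, so let $n\geq3$. Using
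an admissible basis, lift $\lambda$ to a linear map $L:M\to R$ that
takes the value $1$ on some basis vector. Let $B^*$ consist of the
simplices of $B(M,\lambda)$ whose vectors belong to a basis that
contains a vector with $L=1$. Subtracting multiples of that vector, we
can arrange that the added basis vectors have $L\in\{0,1\}$. We have
\[
B(M,L)\subseteq B^*\subseteq B(M,\lambda).
\]
The argument below applies without change to the preimages of these
complexes in an inflation, since an inflation of an inflation is an
inflation.

We use the following standard fact. Divide the vertices of a complex
$Y$ into good and bad ones, and let $Y_0$ be the full subcomplex on the
good ones. Suppose that for each simplex $\tau$ with $k\geq1$ vertices,
all of them bad, the \emph{good link} $\mathrm{lk}(\tau)\cap Y_0$ is
$(n-k-3)$-acyclic. Then $H_i(Y,Y_0)=0$ for $i\leq n-3$. To see this,
filter by the number of bad vertices.

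For $\tau\in B^*$ with $k$ vertices, let $M_\tau=M/\langle\tau\rangle$
and $J_\tau=L(\langle\tau\rangle)$, and let $L_\tau:M_\tau\to R/J_\tau$
be induced by $L$. We colour bases of $M_\tau$ with the colours that
$\tau$ does not use. Let $\Lambda(\tau)$ be the complex of all $\rho$,
disjoint from $\tau$, such that $\tau\cup\rho$ is a proper subset of an
ordered basis on which $L\in\{0,1\}$ outside $\tau$. This is an
inflation of $B(M_\tau,L_\tau)$, so it is $(n-k-3)$-acyclic by
induction.

\medskip\noindent\emph{Step 1: $H_i(B(M,\lambda),B^*)=0$ for
$i\leq n-3$.}
There is nothing to prove if $\mathfrak b=0$, so assume
$\mathfrak b\neq0$. We use the notation $M_\sigma$, $J_\sigma$,
$L_\sigma$ for any simplex $\sigma$. Note that $\sigma\in B^*$ if
$L_\sigma$ takes the value $1$ on a member of a basis of $M_\sigma$.

If $\sigma$ has at most $n-3$ vertices, then the stable range condition
lifts $L_\sigma$ to a surjection $M_\sigma\to R$. Its kernel is free,
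so $\sigma\in B^*$.

Let $\sigma\notin B^*$ have $n-2$ vertices, and extend it to an
admissible basis by vectors $x$ and $y$. Exchanging $x$ and $y$, or
adding a vector of $\sigma$ to $x$, we may assume that $\lambda(x)=1$.
The ideal $J=L(\langle\sigma,y\rangle)$ is nonzero, since otherwise
$L(x)$ would be a unit and $\sigma$ would lie in $B^*$. Now $L(x)$ is a
unit modulo $\mathfrak bJ$. By Lemma~\ref{l:curve} there is a vector
$u\in x+\mathfrak b\langle\sigma,y\rangle$ such that
$\SL_2=\mathbf E_2$ over every quotient of $R/(L(u))$. Give $u$ the
colour of $x$. Then $\sigma\cup u$ is a simplex of $B(M,\lambda)$.

Let $\sigma'$ be a facet of $\sigma\cup u$ other than $\sigma$. Then
$L_{\sigma'}$ is a unimodular row of length two over $R/J_{\sigma'}$,
and $L(u)\in J_{\sigma'}$. So this row is the first row of a matrix in
$\mathbf E_2(R/J_{\sigma'})$. That matrix lifts to $\mathbf E_2(R)$,
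and hence $\sigma'\in B^*$. Thus $\sigma$ is a boundary modulo $B^*$.

\medskip\noindent\emph{Step 2: $H_i(B^*,B(M,L))=0$ for $i\leq n-3$.}
Call a vertex bad if $L\notin\{0,1\}$ on it. The good link of a bad
simplex $\tau$ is contained in $\Lambda(\tau)$, and we claim that they
are equal. Take $\rho\in\Lambda(\tau)$, with a basis as in the
definition. If no vector outside $\tau$ has $L=1$, then $J_\tau=R$. In
that case we add an element of $\langle\tau\rangle$ to a basis vector
outside $\tau\cup\rho$ to give it $L=1$. So $\tau\cup\rho\in B^*$.

\medskip\noindent\emph{Step 3: $B(M,L)$ is $(n-3)$-acyclic.}
Let $Y'$ be the full subcomplex on the colours $j<n$. The link of a
vertex $\tau$ of colour $n$ is $\Lambda(\tau)$. So
$\widetilde H_i(Y')\to\widetilde H_i(B(M,L))$ is onto for $i\leq n-3$.
This map factors through the full subcomplex $Y$ obtained from $Y'$ by
adding the vertices of colour $n$ with $L=1$. It suffices to show that
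$Y$ is $(n-3)$-acyclic.

Call a vertex of $Y$ bad if it has colour $j<n$ and $L=1$. If $\tau$ is
a bad simplex, then every vector of $M_\tau$ has lifts with any
prescribed value of $L$. So the good link of $\tau$ is an inflation of
$B(M_\tau)$, and $H_i(Y,Y_0)=0$ for $i\leq n-3$. Finally, $Y_0$
contains the join of $B(\ker L)$ with the nonempty set of vertices of
colour $n$, and it has the same $(n-3)$-skeleton as this join. The join
is $(n-3)$-acyclic by induction.\qed

\section{Volodin's complex}\label{s:vol}

Let $\V_n$ be the simplicial complex with vertex set $\SL_n(R)$ in
which a finite set $s$ is a simplex if there is a linear order on
$\{1,\dots,n\}$ that makes $g^{-1}g'$ upper unitriangular for all
$g,g'\in s$. In other words, each column of $g'$ differs from the same
column of $g$ by a combination of earlier columns of $g$. We embed
$\V_{n-1}$ in $\V_n$ by $g\mapsto g\oplus1$.

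For $n\geq3$ we have $\SL_n(R)=\mathbf E_n(R)$, by \cite{Su1} and the
vanishing of $SK_1(\O)$ \cite{BMS}. So $\V_n$ is connected. This
section proves

\begin{proposition}\label{p:vol}
We have $H_q(\V_n,\V_{n-1})=0$ for $q\leq n-3$.
\end{proposition}

\subsection{A cover}

Let $N$ be the complex whose simplices are the nonempty sets of
coloured columns $(j,ge_j)$ of a single matrix $g\in\SL_n(R)$. Its
$(n-2)$-skeleton is $B(R^n)$, so $N$ is $(n-3)$-acyclic by
Proposition~\ref{p:bases}. For $\sigma\in N$, let $\V(\sigma)$ be the
full subcomplex of $\V_n$ on the matrices that have the columns in
$\sigma$.

Let $\G_n$ be the group of pairs $(\gamma,\omega)$, where
$\gamma\in\mathbf{GL}_n(R)$, $\omega$ is a signed permutation matrix,
and $\det\gamma=\det\omega$. It acts on $\V_n$ by
$g\mapsto\gamma g\omega^{-1}$, and compatibly on $N$. For $k<n$ it is
transitive on the ordered simplices of $N$ with $k$ vertices.

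Let $\sigma_k=\{(j,e_j):j>n-k\}$. The map
\[
\begin{pmatrix}g&0\\ *&1\end{pmatrix}\mapsto g\oplus1
\]
is a retraction of $\V(\sigma_k)$ onto $\V_{n-k}$. It is contiguous to
the identity, as one sees by ordering the last $k$ colours first. So
the inclusion $\V_{n-k}\to\V(\sigma_k)$ is a homotopy equivalence.

Let $T=\bigcup_\sigma\sigma\times\V(\sigma)\subseteq N\times\V_n$. The
vertices of any simplex of $\V_n$ have a common column. So the fibres
of $T\to\V_n$ are nonempty simplices, and this map is a homotopy
equivalence. Hence $H_i(N\times\V_n,T)=0$ for $i\leq n-3$. The skeleta
of $N$ give a spectral sequence
\begin{equation}\label{e:ss}
E^1_{p,j}=\bigoplus_{\dim\sigma=p}H_j(\V_n,\V(\sigma))
\ \Longrightarrow\ H_{p+j}(N\times\V_n,T).
\end{equation}

\subsection{Families of embeddings}

Write $n=m+k$, and let $f_i=e_{m+i}$ for $1\leq i\leq k$. We regard the
$f_i$ as the basis of $\Z^k$, with dual basis $f_i^*$. A \emph{state}
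is a triple $(\ep,\phi,u)$ with $\ep\in\Z^k$, $\phi\in(\Z^k)^*$,
$\phi(\ep)=1$, and $u\in\SL_k(\Z)$.

For $g\in\SL_{m+1}(R)$, let $g_{\ep,\phi}\in\SL_n(R)$ fix $\ker\phi$
pointwise and act as $g$ on $R^m\oplus R\ep$, with $\ep$ in the role of
$e_{m+1}$. A state defines the map
\[
g\mapsto g_{\ep,\phi}\cdot(1\oplus u).
\]

A finite set of states is \emph{compatible} if there is a linear order
on $\{1,\dots,k\}$, divided into consecutive intervals $A<B<C$, with
the following properties.
\begin{itemize}
\item All the matrices $u^{-1}u'$ are upper unitriangular for this
order. So $E_A=u\Z^A$ and $E_{AB}=u\Z^{A\cup B}$ do not depend on the
state.
\item All the $\ep$ lie in $E_{AB}$, and they are congruent modulo
$E_A$.
\item All the $\phi$ vanish on $E_A$, and they agree on $E_{AB}$.
\end{itemize}
The compatible sets form a simplicial complex $\Sigma_k$.

\begin{lemma}\label{l:states}
The images of a simplex of $\V_{m+1}$ under a compatible set of states
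together form a simplex of $\V_n$. So the states define a map
$\Sigma_k\times\V_{m+1}\to\V_n$.
\end{lemma}

\begin{proof}
Take the order on $\{1,\dots,m+1\}$ that belongs to the simplex.
Replace $m+1$ by the interval $B$, put $A$ first, and put $C$ last. Let
$g,g'$ be vertices of the simplex, and consider two of the states.

Both $g_{\ep,\phi}$ and $g'_{\ep',\phi'}$ act trivially on $RE_A$ and
on $R^n/(R^m\oplus RE_{AB})$. On the middle subquotient, the two states
induce the same pair $(\bar\ep,\bar\phi)$. So
$g_{\ep,\phi}^{-1}g'_{\ep',\phi'}$ acts there as
$(g^{-1}g')_{\bar\ep,\bar\phi}$. It follows that
$g_{\ep,\phi}^{-1}g'_{\ep',\phi'}$ is unitriangular for our order, in
the basis given by the columns of $1\oplus u$. The matrix
$1\oplus u^{-1}u'$ is also unitriangular for this order, and the lemma
follows.
\end{proof}

\begin{lemma}\label{l:triv}
For $n\geq3$, the group $\G_n$ fixes the image of
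$H_*(\V_{n-1})\to H_*(\V_n)$ pointwise.
\end{lemma}

\begin{proof}
It suffices to check generators. The pair $(d,d)$, with
$d=\mathrm{diag}(1,\dots,1,-1)$, fixes $\V_{n-1}$. Left multiplication
by an elementary matrix in position $(i,n)$ or $(n,i)$ is contiguous to
the inclusion of $\V_{n-1}$: order the colour $n$ last or first,
respectively.

It remains to treat right multiplication by the quarter turn in the
coordinates $i$ and $n$. By symmetry we may take $i=n-1$. Let $k=2$.
The states $(f_1,f_1^*,u)$ and $(f_1,f_1^*,ux)$ are compatible when $x$
is elementary, with $B=\{1,2\}$. Since $\SL_2(\Z)=\mathbf E_2(\Z)$, all
the states $(f_1,f_1^*,u)$ define homotopic maps.
\end{proof}

Let $\Sigma_k^+$ be the full subcomplex on the states in which $u$ is
upper unitriangular for the natural order. A state is \emph{standard at
$i$} if $\phi(f_i)=0$ and $uf_i=f_i$. Every matrix in the image of such
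a state has $f_i$ as its column of colour $m+i$. Let $\Delta$ be the
simplex with vertices $1,\dots,k$, and let $\Delta^J$ be the face
spanned by $J$.

\begin{lemma}\label{l:cone}
There is a continuous map $c_k:\Delta\to\Sigma_k^+$ with
$c_k(1)=(f_1,f_1^*,1)$ that sends each face $\Delta^J$ into the full
subcomplex of states that are standard at every $i\notin J$.
\end{lemma}

\begin{proof}
We induct on $k$, the case $k=1$ being clear. Given a state
$(\ep,\phi,u)$ of $\Sigma^+_{k-1}$, extend $\phi$ by $\phi(f_k)=0$. Let
$u^+$ be $u\oplus1$ with its last column replaced by $\ep+f_k$. Define
maps $\theta_0,\dots,\theta_4$ that send this state to
\begin{gather*}
(\ep,\phi,u\oplus1),\quad(\ep+f_k,\phi,u\oplus1),\quad(\ep+f_k,\phi,u^+),\\
(\ep+f_k,f_k^*,u^+),\quad(f_k,f_k^*,1),
\end{gather*}
respectively. Take a compatible set with intervals $A<B<C$. The union
of its images under two consecutive maps is compatible, with the
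following intervals.
\[
\begin{array}{ll}
\theta_0,\theta_1:&(\{k\}\cup A,\ B,\ C),\text{ with }k\text{ first};\\
\theta_1,\theta_2:&(A,\ B\cup\{k\},\ C),\text{ with }k\text{ just after }B;\\
\theta_2,\theta_3:&(A,\ \{k\},\ B\cup C);\\
\theta_3,\theta_4:&(\{1,\dots,k-1\},\ \{k\},\ \emptyset),\text{ in the natural order}.
\end{array}
\]
In the first three rows, $\{1,\dots,k-1\}$ keeps its given order. In
the third row the new $E_{AB}$ is $E_A+\Z(\ep+f_k)$, and all the
functionals take the value $1$ on $\ep+f_k$.

So the $\theta_l$ are simplicial, and consecutive ones are contiguous.
Each of them preserves being standard at any $i<k$. The image of
$\theta_0$ is standard at $k$, and $\theta_4$ is constant. The linear
homotopies therefore extend $\theta_0c_{k-1}$ over the cone on
$\Delta^{\{1,\dots,k-1\}}$, as required.
\end{proof}

\begin{lemma}\label{l:perm}
Let $2\leq k<n$ and $m=n-k$. In \eqref{e:ss}, all differentials vanish
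on the image of $H_j(\V_{m+1},\V_m)\to H_j(\V_n,\V(\sigma_k))$.
\end{lemma}

\begin{proof}
Lemmas~\ref{l:states} and~\ref{l:cone} give a map
$F:\Delta\times\V_{m+1}\to\V_n$ that is the inclusion over the vertex
$1$. Over $\Delta^J$, the columns of colour $m+i$ with $i\notin J$ are
standard.

For $g\in\V_m$, each state sends $g$ to a matrix $g\oplus u$ with $u$
upper unitriangular. So on $\Delta\times\V_m$ there is a linear
homotopy from $F$ to $(y,g)\mapsto g\oplus1$, and it keeps the same
columns standard. We incorporate this homotopy by replacing $\V_{m+1}$
with the mapping cylinder $\V'$ of $\V_m\to\V_{m+1}$. Then
$F:\Delta\times\V'\to\V_n$ is the projection to $\V_m$ on the free end
$\Delta\times\V_m$.

Identify $\sigma=\sigma_k$ with a second copy of $\Delta$, and let
\[
\Omega=\bigcup_{J\cap J'=\emptyset}\Delta^J\times\sigma^{J'}
\subseteq\Delta\times\sigma.
\]
The projection $\Omega\to\partial\sigma$ has simplices as fibres. So
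there is a class $\zeta\in H_{k-1}(\Delta\times\sigma,\Omega)$ that
projects to the fundamental class of $(\sigma,\partial\sigma)$. The
formula $(y,y',g)\mapsto(y',F(y,g))$ defines a map of pairs
\[
(\Delta\times\sigma,\Omega)\times(\V',\V_m)\to(N\times\V_n,T).
\]
For $w\in H_j(\V',\V_m)$, the image of $\zeta\times w$ is a cycle of
filtration $k-1$. In $H_{k-1}(\Delta\times\sigma,\Delta\times\partial\sigma)$
the class $\zeta$ equals that of $\{1\}\times\sigma$. So this cycle
represents the image of $w$ in $E^1_{k-1,j}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:vol}}

We induct on $n$. Suppose that $q\leq n-3$ is minimal with
$H_q(\V_n,\V_{n-1})\neq0$. As $\V_n$ is connected, $q\geq1$ and
$n\geq4$.

We first show that $E^2_{0,q}=0$. The higher differentials into
$E_{0,q}$ come from $E_{k-1,j}$, where $k\geq3$ and $j=q-k+2\geq0$. Put
$m=n-k\geq1$, so that $j<q$ and $j\leq m-1$. By induction and the
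minimality of $q$, we have $H_j(\V_l,\V_{l-1})=0$ for
$m+2\leq l\leq n$. So $H_j(\V_{m+1},\V_m)$ maps onto $H_j(\V_n,\V_m)$.
By Lemma~\ref{l:perm} and the $\G_n$-action, these differentials
vanish. Hence $E^2_{0,q}=E^\infty_{0,q}=0$.

Next we show that $H_{q-1}(\V(a))\to H_{q-1}(\V_n)$ is injective for
each vertex $a$ of $N$. By induction, $H_{q-1}(\V_{n-2})$ maps onto
$H=H_{q-1}(\V_{n-1})$. So $\G_{n-1}$ acts trivially on $H$, by
Lemma~\ref{l:triv}. The stabilizer of $\sigma_1$ in $\G_n$ acts on
$H_{q-1}(\V(\sigma_1))=H$ through $\G_{n-1}$. Hence every
$H_{q-1}(\V(a))$ is canonically identified with $H$.

For an edge $\{a,b\}$, the two resulting maps from $H_{q-1}(\V(a,b))$
to $H$ agree. Indeed, the vertices of $\sigma_2$ are exchanged by an
element of $\G_n$ that fixes $\V_{n-2}$ pointwise. So the sum of the
connecting maps $H_q(\V_n,\V(a))\to H$ factors through $E^2_{0,q}=0$.
These connecting maps therefore vanish, which proves injectivity.

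It follows that $H_q(\V_n,\V(a))$ is the quotient of $H_q(\V_n)$ by the
image of $H_q(\V(a))$. By Lemma~\ref{l:triv} this image does not depend
on $a$. Call the common quotient $Q$.

For an edge $\{a,b\}$, the exact sequence of a triple now shows that
$H_q(\V_n,\V(a,b))$ is generated by the images of $H_q(\V_n)$ and of
$H_q(\V(a),\V(a,b))$. Its two maps to $Q$ agree on the first image.
They both vanish on the second, by Lemma~\ref{l:perm} with $k=2$. So
$E^2_{0,q}$ maps onto $Q$, and $Q=0$. This contradicts the choice of
$q$.\qed

\section{Body of the proof}\label{s:body}

Theorem~\ref{t:main} is vacuous for $n=2$, so let $n\geq3$.

\subsection{The homology of $\V_n$}

\begin{lemma}\label{l:fg}
For $q\leq n-3$, the abelian group $H_q(\V_n)$ is finitely generated.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:vol}, $H_q(\V_n)=H_q(\bigcup_l\V_l)$. Suslin
proved that the stable Volodin space of a ring $R$ is homotopy
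equivalent to $\Omega B\mathbf{GL}(R)^+$ \cite{Su2}, and
$\bigcup_l\V_l$ is one of its components. So this union is a connected
$H$-space with homotopy groups $K_{i+1}(R)$, $i\geq1$. By Quillen's
theorems, $K_{i+1}(\O[t])=K_{i+1}(\O)$ \cite{Qu1}, and these groups are
finitely generated \cite{Qu2}. By Serre's theorem, the homology groups
are finitely generated too.
\end{proof}

\subsection{Mapping $\V_n$ to $X$}

\begin{lemma}\label{l:map}
There is a $\Gamma$-equivariant continuous map $\V_n\to X$.
\end{lemma}

\begin{proof}
Let $s$ be a simplex of $\V_n$. For $i\neq j$, let $d_{ij}$ be the
largest degree of the $(i,j)$-entry of a matrix $g^{-1}g'$ with
$g,g'\in s$. Call $(i,j)$ \emph{active} if $d_{ij}\neq-\infty$. The
active pairs are contained in a linear order. So
\[
\A(s)=\{x\in\A:x_i-x_j\geq d_{ij}\text{ for all active }(i,j)\}
\]
is a nonempty convex subcomplex of $\A$.

Let $\Pi(s)$ be the union of the faces $P$ such that $i\prec_Pj$ for
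all active $(i,j)$. These are the faces dual to the cones of the braid
arrangement that lie in the nonempty open convex set
$\{y:y_i>y_j\text{ for all active }(i,j)\}$. So $\Pi(s)$ is homotopy
equivalent to that set, and it is contractible.

Each $g^{-1}g'$ lies in $G(P,\tau)$ for every cell $P\times\tau$ of
$\Pi(s)\times\A(s)$. Hence the image $X(s)$ of
$\{g\}\times\Pi(s)\times\A(s)$ in $X$ does not depend on $g\in s$. It
is a contractible subcomplex, $X(\gamma s)=\gamma X(s)$, and
$X(s)\subseteq X(s')$ when $s'\subseteq s$.

An element of $\Gamma$ that stabilizes $s$ is unipotent and of finite
order, so it is trivial. We can therefore build the map equivariantly,
by induction on the skeleta of the barycentric subdivision, sending the
simplex $s_0\subset\dots\subset s_p$ into $X(s_0)$.
\end{proof}

\subsection{Applying the criterion}

We use the following form of the criterion of Bieri--Eckmann and Brown
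\cite[Theorem 1.3]{Bi}.

\begin{crit}\label{c:lim}
A group $G$ is of type $FP_m$ if and only if
$\varinjlim H^i(G;M_\alpha)=0$ for all $i\leq m$ and all directed
systems of $G$-modules with $\varinjlim M_\alpha=0$.
\end{crit}

\begin{lemma}\label{l:FP}
The group $\Gamma$ is of type $FP_{n-2}$.
\end{lemma}

\begin{proof}
Let $1\leq m\leq n-2$, and assume by induction that $\Gamma$ is of type
$FP_{m-1}$. Fix a system $(M_\alpha)$ of $\Gamma$-modules with limit
$0$. For a $\Gamma$-complex $Y$, put
$\mathcal H^i(Y)=\varinjlim H^i_\Gamma(Y;M_\alpha)$. We must show that
$\mathcal H^m(\mathrm{pt})=0$.

The complex $X_0$ has finitely many orbits of cells. Their stabilizers
are finitely generated nilpotent groups, so they are of type
$FP_\infty$. Hence $\mathcal H^*(X_0)=0$. By Proposition~\ref{p:X},
$\mathcal H^m(X)=0$. By Lemma~\ref{l:map}, the map
$\mathcal H^m(\mathrm{pt})\to\mathcal H^m(\V_n)$ is therefore zero.

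Since $\V_n$ is connected, this map is an edge map of the spectral
sequence
\[
E_2^{a,b}=\varinjlim H^a\big(\Gamma;H^b(\V_n;M_\alpha)\big)
\ \Longrightarrow\ \mathcal H^{a+b}(\V_n).
\]
For $b\leq n-3$, Lemma~\ref{l:fg} and the universal coefficient theorem
give $\varinjlim H^b(\V_n;M_\alpha)=0$. As $\Gamma$ is of type
$FP_{m-1}$, we get $E_2^{a,b}=0$ for $a\leq m-1$ and $b\leq n-3$. This
range contains the source of every differential into $E^{m,0}$. So the
edge map is injective, and $\mathcal H^m(\mathrm{pt})=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For $n=3$ we are done, since $FP_1$ is equivalent to $F_1$. For
$n\geq4$ it remains to show that $\Gamma$ is finitely presented.

The Steinberg group $\mathbf{St}_n(R)$ is perfect and maps onto
$\Gamma$. It is finitely presented, because $n\geq4$ and $R$ is a
finitely presented ring \cite[Theorem 3]{KM}. The kernel of
$\mathbf{St}_n(R)\to\Gamma$ is central, because $n\geq4$ and $R$ is
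commutative \cite{vdK1}. So this kernel is a quotient of $H_2(\Gamma)$,
which is finitely generated by Lemma~\ref{l:FP}. Thus $\Gamma$ is
finitely presented and of type $FP_{n-2}$, and so it is of type
$F_{n-2}$.
\end{proof}

\end{document}
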